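\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\swapnumbers
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newcommand{\SP}{\textsf{\#P}}
\newcommand{\PPA}{\textsf{PPA}}
\newcommand{\PPAD}{\textsf{PPAD}}
\newcommand{\sgn}{\operatorname{sgn}}

\title{Smith's theorem in bipartite graphs:\\ halving is in \SP, searching is \PPAD-complete}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a graph with all degrees odd, every edge lies in an even number of Hamiltonian cycles. Ikenmeyer and Pak asked whether half of this number is in \SP{} for cubic graphs, and Papadimitriou asked how hard it is to find a second Hamiltonian cycle.

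We answer both questions for bipartite graphs with odd degrees. The cycles through an edge split evenly according to an explicit sign, so half their number is in \SP. Finding a second Hamiltonian cycle is \PPAD-complete. Thus the two halves have a simple description, but there is no efficient bijection between them unless \PPAD{} is easy. The counting question for non-bipartite cubic graphs remains open, and our hard instances are not cubic.
\end{abstract}

\section{Introduction}

\subsection{Foreword}
\emph{Smith's theorem} says that in a cubic graph $G$, the number $N_e(G)$ of Hamiltonian cycles through an edge $e$ is even~\cite{Tut46}. Thomason's \emph{lollipop argument} extends this to all graphs with odd degrees~\cite{Tho78}. The theorem raises two computational questions.

First, what does $N_e(G)/2$ count? Ikenmeyer and Pak made this precise by asking whether this function of cubic graphs is in \SP{} \cite[\S1.3]{IP22}. They expected a negative answer, and Pak stated this as a conjecture in \cite[\S3.2]{Pak22}.

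Second, given one Hamiltonian cycle, how hard is it to find another? Papadimitriou used this problem to motivate the class \PPA{} and left its complexity open~\cite{Pap94}. We know of no published hardness result for it.

For bipartite graphs with odd degrees we settle both questions, and the answers differ from the expected ones. The half count \emph{is} in \SP. The search problem is complete for \PPAD, the directed subclass of \PPA, and so is equivalent to computing a Nash equilibrium.

\subsection{Motivational examples and non-examples}
The following earlier results explain what is needed for each answer.

\smallskip\noindent
(1) In Sperner's lemma the rainbow triangles have orientations, and the numbers of the two kinds differ by one. This gives a \SP{} formula for half the number of remaining triangles, with no need for an efficient pairing \cite[\S1.2]{IP22}.

\smallskip\noindent
(2) For the leaves of an undirected graph of maximum degree two there is no such orientation. Relative to an oracle, half their number is not in \SP{} \cite[\S8]{IP22}. The lollipop argument produces an undirected graph, so Smith's theorem appears to be of this second kind.

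\smallskip\noindent
(3) Some undirected parity arguments can be oriented. Shapley did this for the Lemke--Howson algorithm~\cite{Sha74}. V\'egh and von Stengel did it for Edmonds' room partitions of oriented Euler complexes, including perfect matchings of Euler digraphs~\cite{VvS15}. Their sign, a permutation parity times local orientations, is the closest precedent for ours.

\smallskip\noindent
(4) Thomassen proved that a bipartite Hamiltonian graph has a second Hamiltonian cycle whenever all degrees in one color class are at least three~\cite{Tho96}. Bj\"orklund, Kaski and Nederlof find one in linear time in bipartite Pfaffian graphs of minimum degree three~\cite{BKN23}. For cubic graphs, the lollipop algorithm can take exponentially many steps \cite{Kra99,Cam01}; see \cite{DMSZ20} for exponential-time upper bounds. These lower bounds concern a single algorithm, and do not show that the problem is hard.

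\section{Definitions, notations and first steps}

\subsection{Basic notation}
Input graphs are finite and simple. The color classes of a bipartite graph are denoted $S$ and $T$. We assume $|S|=|T|$, since otherwise there is no Hamiltonian cycle. In auxiliary multigraphs, a loop is a cycle and contributes $2$ to the degree.

Recall that \PPAD{} consists of the search problems reducible to the following one. A digraph with all indegrees and outdegrees at most one is given by successor and predecessor circuits, together with a source; find a sink or another source~\cite{Pap94}.

The problem \textsc{BipartiteSmith} takes a bipartite graph with all degrees odd and a Hamiltonian cycle $H$, and asks for a Hamiltonian cycle other than $H$. In the \emph{rooted} version an edge $e$ of $H$ is also given, and the output must contain $e$.

\subsection{Two doubling lemmas}
The next two lemmas let us work with a prescribed edge, and ignore the degrees in one color class. Their constructions and bijections are computable in polynomial time.

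\begin{lemma}[Removing the root]\label{l:root}
Let $G$ be a Hamiltonian bipartite graph with all degrees odd, and let $e$ be an edge. There is a bipartite graph with all degrees odd whose Hamiltonian cycles are in bijection with the ordered pairs of Hamiltonian cycles of $G$ through $e$.
\end{lemma}

\begin{proof}
Write $e=xy$. Take two copies of $G$, and replace the edges $x_1y_1,x_2y_2$ by $x_1y_2,x_2y_1$. The new edges form a cut, so every Hamiltonian cycle uses both.
\end{proof}

\begin{lemma}[Repairing parities]\label{l:parity}
Let $G$ be a Hamiltonian bipartite graph in which all vertices of $T$ have odd degree, and let $e$ be an edge. There is a bipartite graph $G'$ with all degrees odd, and an edge $e'$, such that the Hamiltonian cycles of $G'$ through $e'$ are in bijection with the ordered pairs of Hamiltonian cycles of $G$ through $e$.
\end{lemma}

\begin{proof}
Write $e=rt$ with $r\in S$, and let $D$ be the set of vertices of even degree in $S\setminus\{r\}$. Take $G$ and a disjoint copy $G^*$. Replace $rt$ and $r^*t^*$ by $e'=rr^*$ and $tt^*$. For each $s\in D$, add the edges $sr^*$ and $s^*r$. The resulting graph $G'$ is bipartite, with color classes $S\cup T^*$ and $T\cup S^*$.

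The degrees in $G$ of the vertices of $S$ sum to $|T|=|S|$ modulo $2$. Hence $S$ contains an even number of vertices of even degree, and $\deg_G(r)+|D|$ is odd. This is the degree of $r$ and of $r^*$ in $G'$. All other degrees are odd by construction.

Consider a Hamiltonian cycle through $e'$, and let $U=V(G)\setminus\{r\}$. The set $U$ has one more vertex in $T$ than in $S$. Therefore the cycle has two more edges leaving $U$ from $T$ than from $S$. The edges leaving $U$ from $T$ are $tt^*$ and the edges to $r$, and the cycle uses at most one of the latter. So it uses $tt^*$, one edge from $U$ to $r$, and no other edge leaving $U$. Its restriction to $V(G)$, together with $e$, is then a Hamiltonian cycle of $G$. The same holds for $G^*$. Conversely, any two such cycles combine into a Hamiltonian cycle of $G'$ through $e'$.
\end{proof}

\section{Main results}

\subsection{The sign theorem}

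\begin{theorem}[Sign theorem]\label{t:sign}
Let $G$ be a bipartite graph in which all vertices of one color class have odd degree, and let $e$ be an edge. There is an explicit sign $\sgn(H)\in\{\pm1\}$, computable in polynomial time from $(G,e,H)$, such that exactly half of the Hamiltonian cycles $H$ through $e$ are positive.
\end{theorem}

\begin{corollary}\label{c:SP}
On these graphs, and in particular on bipartite cubic graphs, the function $N_e(G)/2$ is in \SP.
\end{corollary}

Indeed, the witnesses are the positive Hamiltonian cycles through $e$.

\subsection{The completeness theorem}

\begin{theorem}[Completeness theorem]\label{t:main}
\textsc{BipartiteSmith} and its rooted version are \PPAD-complete. Both remain \PPAD-complete if the condition that all degrees are odd is relaxed to the condition that all degrees in one color class are at least three.
\end{theorem}

The last assertion determines the complexity of Thomassen's theorem from~\cite{Tho96}.

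Ikenmeyer and Pak observed that a polynomial-time pairing of the cycles would put $N_e(G)/2$ in \SP. Any such pairing finds a second cycle, so Corollary~\ref{c:SP} is unlikely to have a proof of this kind.

\begin{corollary}
Suppose that not every problem in \PPAD{} is solvable in polynomial time. Then, for bipartite graphs with odd degrees, no polynomial-time algorithm computes a fixed-point-free involution on the Hamiltonian cycles through a given edge. Also, finding a second Hamiltonian cycle in a bipartite cubic graph is not \PPA-hard, unless $\PPA=\PPAD$.
\end{corollary}

\subsection{Structure of the paper}
Section~\ref{s:sign} proves Theorem~\ref{t:sign} and membership in \PPAD. Section~\ref{s:net} introduces a \PPAD-hard problem about flows in networks. Section~\ref{s:cycles} turns these flows into Hamiltonian cycles and completes the proof of Theorem~\ref{t:main}. The only external result used in the proofs is Theorem~\ref{t:pure}. Section~\ref{s:open} lists open problems.

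\section{The sign theorem}\label{s:sign}

\subsection{Signed lollipops}
Let all vertices of $T$ have odd degree. Number each of $S$ and $T$ by $1,\dots,n$, so that a bijection $T\to S$ has a sign. Let $t\in T$ have neighbors $x_0<\dots<x_{d-1}$. For $i\ne j$, put
\[
\varepsilon_t(x_i,x_j)=
\begin{cases}
+1&\text{if }\ (j-i)\bmod d\ \in\ \{1,\dots,(d-1)/2\},\\
-1&\text{otherwise.}
\end{cases}
\]
Since $d$ is odd, we have $\varepsilon_t(x,y)=-\varepsilon_t(y,x)$. Moreover, for fixed $x$, exactly half of the neighbors $y\neq x$ satisfy $\varepsilon_t(x,y)=+1$.

A \emph{lollipop} is a sequence
\[
\lambda=(s_1,t_1,s_2,t_2,\dots,s_n,t_n,s_{n+1}),\qquad s_i\in S,\ t_i\in T,
\]
such that $s_1t_1\dots s_nt_n$ is a Hamiltonian path with first edge $e$, and $s_{n+1}$ is a neighbor of $t_n$ other than $s_n$. It is \emph{closed} if $s_{n+1}=s_1$. Closed lollipops correspond bijectively to Hamiltonian cycles through $e$. Let $\pi_\lambda$ be the bijection $t_i\mapsto s_i$, and define
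\begin{equation}
\sgn(\lambda)\ =\ \sgn(\pi_\lambda)\ \prod_{i=1}^n\varepsilon_{t_i}(s_i,s_{i+1}).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:sign}]
We use the two moves of Thomason's argument, and show that both reverse the sign.

The involution $\beta$ acts on all lollipops and changes only $s_{n+1}$. It exchanges the $j$-th neighbor $y$ of $t_n$ with $\varepsilon_{t_n}(s_n,y)=+1$ and the $j$-th neighbor with $\varepsilon_{t_n}(s_n,y)=-1$. Clearly it reverses the sign.

The involution $\alpha$ acts on lollipops that are not closed. Here $s_{n+1}=s_k$ for some $1<k<n$, and $\alpha$ reverses the final cycle:
\[
\alpha(\lambda)=(s_1,t_1,\dots,t_{k-1},\,s_k,\,t_n,s_n,t_{n-1},\dots,s_{k+1},t_k,\,s_k).
\]
Let $m=n-k+1$. Each of the $m$ factors $\varepsilon_{t_i}$ with $i\ge k$ changes sign. For these $i$, the bijection now sends $t_i$ to $s_{i+1}$ instead of $s_i$, so it is multiplied by an $m$-cycle. The total change of sign is $(-1)^m(-1)^{m-1}=-1$.

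Thus the signs sum to zero over all lollipops, and also over those that are not closed. Hence they sum to zero over the closed ones.
\end{proof}

\subsection{Membership in \PPAD}

\begin{proposition}\label{p:member}
Given a bipartite graph with all degrees in $T$ at least three, a Hamiltonian cycle $H$ and an edge $e$ of $H$, finding another Hamiltonian cycle through $e$ is in \PPAD.
\end{proposition}

\begin{proof}
Delete edges outside $H$ until all degrees in $T$ equal three. After negating all signs if necessary, assume that $H$ is positive. Draw an arc from each positive lollipop $\lambda$ to $\beta(\lambda)$, and from each negative lollipop $\lambda$ that is not closed to $\alpha(\lambda)$.

Lollipops that are not closed have indegree and outdegree one. The positive closed lollipops are the sources, and the negative closed lollipops are the sinks. Successors and predecessors are computable in polynomial time, and $H$ is a source.
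\end{proof}

\section{Networks}\label{s:net}

\subsection{An informal view of the reduction}
The usual gadgets for Hamiltonicity are of no use here. They either have even degrees or multiply the number of cycles, while we need the given cycle to be the only one that does not encode a solution.

We first encode a \PPAD-hard problem by flows in a network, with the zero flow as the only trivial flow. We then build a graph whose Hamiltonian cycles run along a fixed backbone and take short detours, which record a flow. To make the degrees in $T$ odd, we add edges to the first vertex of the backbone. The order of the backbone guarantees that using any of these edges closes the cycle too early.

\subsection{Pure circuits}
An instance of \textsc{Pure-Circuit} has nodes $1,\dots,n$ and gates of two types. Each gate involves three distinct nodes, and each node is the output of exactly one gate. A solution assigns values $x_w\in\{0,1,\bot\}$ to the nodes, subject to the following conditions.
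\begin{itemize}
\item \textsf{NOR} with inputs $u,v$ and output $w$: if $x_u=x_v=0$ then $x_w=1$; if $x_u=1$ or $x_v=1$ then $x_w=0$.
\item \textsf{PURIFY} with input $u$ and outputs $v,w$: at least one of $x_v,x_w$ is in $\{0,1\}$; if $x_u\in\{0,1\}$ then $x_v=x_w=x_u$.
\end{itemize}

\begin{theorem}[{\cite[Thm.~2.1]{DFHM22}}]\label{t:pure}
\textsc{Pure-Circuit} is \PPAD-complete.
\end{theorem}

\subsection{Merges and readers}

\begin{definition}
A \emph{network} is a digraph without loops, with vertices of two types. A \emph{merge} has exactly one outgoing arc. A \emph{reader} has two incoming arcs, the \emph{line input} $a$ and the \emph{control} $c$. It has three outgoing arcs, the \emph{line output} $a'$ and the \emph{exits} $b_0,b_1$.

A \emph{flow} assigns $0$ or $1$ to every arc, as follows. At a merge, the incoming values sum to the outgoing value. At a reader, the set of arcs with value $1$ is one of the five \emph{states}
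\begin{equation}\label{eq:states}
\varnothing,\qquad \{a,a'\},\qquad \{c,b_0\},\qquad \{a,a',c,b_1\},\qquad \{a,c,b_0,b_1\}.
\end{equation}
\end{definition}

In the first four states, the line passes through unchanged and its value selects an exit for the control. This is the switch gate of conservative logic~\cite{FT82}. In the fifth state, which we call \emph{absorbing}, the line is cut off and both exits are used.

\begin{proposition}\label{p:net}
From an instance of \textsc{Pure-Circuit} one can construct in polynomial time a network such that every nonzero flow yields a solution in polynomial time.
\end{proposition}

\begin{proof}
For each node $w$ take three merges $m_w,z_w^0,z_w^1$, with indices modulo $n$.
\begin{itemize}
\item If $w$ is an output of a \textsf{PURIFY} gate with input $u$, add one reader, called a \emph{reader of $u$}. Its control comes from $m_w$, and its exits $b_0,b_1$ go to $z_w^0,z_w^1$ respectively.
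\item If $w$ is the output of a \textsf{NOR} gate with inputs $u,v$, add a reader of $u$ and a reader of $v$. The control of the first comes from $m_w$, and its exit $b_0$ is the control of the second. Both exits $b_1$ go to $z_w^0$. The exit $b_0$ of the second reader goes to $z_w^1$.
\end{itemize}
Finally, each node $u$ has two \emph{rails}. Rail $0$ is a single arc from $z_u^0$ to $m_{u+1}$. Rail $1$ is a path from $z_u^1$ to $m_{u+1}$ that runs along the lines of all readers of $u$, in any order. By \eqref{eq:states}, the values of a flow never increase along a rail.

Fix a flow, and call $w$ \emph{active} if the arc leaving $m_w$ has value $1$. A reader with control $0$ has value $0$ on both exits. So if $w$ is not active, both of its rails vanish and $w+1$ is not active. Going around the ring, no node is active and the flow is zero. Hence in a nonzero flow all nodes are active.

A reader with control $1$ uses at least one exit, so at least one rail of each node $w$ starts with value $1$. Put $x_w=i$ if only rail $i$ does, and $x_w=\bot$ if both do.

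If $x_u=0$, then rail $1$ of $u$ vanishes. If $x_u=1$, then rail $0$ vanishes; since $u+1$ is active, rail $1$ ends with value $1$ and so equals $1$ throughout. In both cases, a reader of $u$ with control $1$ uses the exit $b_{x_u}$ only.

This gives the \textsf{PURIFY} condition for $x_u\in\{0,1\}$, and the \textsf{NOR} condition for $x_u=x_v=0$. If $x_u=1$ or $x_v=1$ in a \textsf{NOR} gate, then the exit $b_0$ of the second reader has value $0$, so $x_w=0$.

Finally, an output of a \textsf{PURIFY} gate equals $\bot$ only if its reader is absorbing. At most one reader of $u$ is absorbing, since the rail vanishes after it. So the two outputs are not both $\bot$.
\end{proof}

\section{From flows to Hamiltonian cycles}\label{s:cycles}

\subsection{Link systems}
A \emph{link system} consists of a set of \emph{junctions} and a set of \emph{links}. Each link has two \emph{ends}, and each end has two distinct junctions as its \emph{options}. Choosing an option for every end turns the links into the edges of a multigraph on the junctions. The choice is a \emph{tour} if this multigraph is a single cycle through all junctions.

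The \emph{graph} of a link system is defined as follows. The class $T$ consists of the ends. The class $S$ consists of the junctions and one \emph{midpoint} for each link. Each end is adjacent to its two options and to the midpoint of its link, so it has degree three. Midpoints have degree two, so a Hamiltonian cycle uses exactly one option of each end. Therefore Hamiltonian cycles are in bijection with tours.

\begin{lemma}[Hexagon]\label{l:hex}
Let $(w_0,\dots,w_5)$ be a cyclic sequence of junctions, not necessarily distinct. There is a gadget with three links and two private junctions that acts in a tour as a single edge, chosen from the six edges $w_iw_{i+1}$. Each of the six choices is realized in exactly one way.
\end{lemma}

\begin{proof}
Write the sequence as $(f_1,g_2,f_3,g_1,f_2,g_3)$, so that its consecutive pairs are the pairs $f_ig_k$ with $i\ne k$. Let $u,v$ be the private junctions. For $i=1,2,3$, the ends of link $i$ have options $\{u,f_i\}$ and $\{v,g_i\}$.

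In a tour, $u$ and $v$ have degree two. So exactly one link $i$ chooses $f_i$, and exactly one link $k$ chooses $g_k$. If $i=k$, the other two links form a cycle on $\{u,v\}$, which is impossible. If $i\neq k$, the three links form the path $f_i,v,u,g_k$.
\end{proof}

\subsection{Zone systems}

\begin{definition}
A \emph{zone system} has a set $Q$ of \emph{sites}, partitioned into \emph{zones}. Each zone has a designated \emph{gate} and a designated \emph{last site}, which are sites of that zone and may coincide. Every site $q$ has a \emph{station} $\hat q$, a new point that we count as part of the zone of $q$.

There is also a family of \emph{tokens}. A token is a path with at least three edges, whose endpoints are stations and whose other vertices are sites. We require:
\begin{itemize}
\item[(Z1)] A token edge between two different zones joins their gates. Such an edge is called \emph{crossing}.
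\item[(Z2)] If $q$ is not the last site of its zone, every token edge at $\hat q$ joins $\hat q$ to $q$.
\end{itemize}
A \emph{selection} picks one edge from each token. Identifying each $\hat q$ with $q$ turns a selection into a multigraph on $Q$. The edges that were incident to a station are \emph{marked}. The selection is \emph{valid} if this multigraph is $2$-regular and each of its cycles has exactly one marked edge.
\end{definition}

\begin{lemma}\label{l:cross}
Suppose the multigraph of a selection is $2$-regular and each of its cycles has a marked edge. Then no crossing edge is selected.
\end{lemma}

\begin{proof}
An even number of selected edges leave each zone, and all of them leave from the gate. So a gate meets either no selected crossing edges or two of them. Hence a cycle with a crossing edge consists entirely of crossing edges. None of these is marked, a contradiction.
\end{proof}

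\begin{lemma}[Splitting]\label{l:split}
Let $(v_0,\dots,v_5)$ be a token with $v_2,v_3$ in the same zone. Add a new site $z$ to this zone, and replace the token by
\[
(v_0,v_1,v_2,z,\hat z)\qquad\text{and}\qquad(\hat z,z,v_3,v_4,v_5).
\]
The valid selections of the old and the new zone system are in bijection.
\end{lemma}

\begin{proof}
Conditions (Z1) and (Z2) are preserved. There are three ways for $z$ to have degree two. The second token may select $\hat zz$ while the first selects $v_0v_1$ or $v_1v_2$. The first may select $z\hat z$ while the second selects $v_3v_4$ or $v_4v_5$. Or they may select $v_2z$ and $zv_3$.

These five choices correspond to the five edges of the old token. In the first four, the multigraph gains a marked loop. In the last, the unmarked edge $v_2v_3$ is subdivided. Validity is unaffected in each case.
\end{proof}

\subsection{The backbone}
The following proposition is the main step of the reduction.

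\begin{proposition}\label{p:backbone}
Given a zone system whose tokens have three or four edges, one can construct a bipartite graph $G$ with all degrees in $T$ equal to three, and an edge $e$, such that the valid selections are in bijection with the Hamiltonian cycles through $e$. The construction and both directions of the bijection are computable in polynomial time.
\end{proposition}

\begin{proof}
\emph{Construction.} List the sites as $q_1,\dots,q_m$, zone by zone, with the last site of each zone listed last in that zone. The junctions are the sites, the stations, a new \emph{root} $r$, and the private junctions of the hexagons below. Take links $L_0,\dots,L_m$ with the following options:
\[
\begin{array}{l|cc}
&\text{first end}&\text{second end}\\\hline
L_0&\{r,\ q_1\}&\{\hat q_1,\ r\}\\
L_i\ \ (0<i<m)&\{\hat q_i,\ q_i\}&\{\hat q_{i+1},\ r\}\\
L_m&\{\hat q_m,\ q_m\}&\{r,\ q_m\}
\end{array}
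\]
For a token $(v_0,\dots,v_4)$, add the hexagon on $(r,v_0,\dots,v_4)$. For a token $(v_0,\dots,v_3)$, add the hexagon on $(r,v_0,\dots,v_3,r)$.

By Lemma~\ref{l:hex}, in a tour each hexagon contributes one edge. This is either an edge of its token or an edge from $r$ to a station. A loop at $r$ cannot occur in a tour.

Let $G$ be the graph of this link system, and let $e$ join $r$ to the first end of $L_0$. From now on we consider only tours in which this end chooses $r$.

\smallskip
\emph{Claim. In every such tour, the other edge at $r$ is the second end of $L_m$.}

Suppose not. Then there is an index $k$ with $1\le k\le m$ such that the other edge at $r$ is either the second end of $L_{k-1}$ or a hexagon edge $r\hat q_k$. As $r$ has degree two, there are no further exceptions: the second end of $L_{i-1}$ is at $\hat q_i$ for all $1\le i\le m$ with $i\ne k$, and every other hexagon contributes an edge of its token.

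Walk along the tour from $r$, starting with $L_0$. We show by induction that the walk traverses $L_0,L_1,\dots,L_{k-1}$ in this order, each from its first end to its second, without using $L_m$. Let $1\le i<k$, and suppose the walk has arrived at $\hat q_i$ along $L_{i-1}$.

First suppose $q_i$ is not the last site of its zone. If the first end of $L_i$ is at $\hat q_i$, the walk continues along $L_i$. Otherwise this end is at $q_i$, and the other edge at $\hat q_i$ is a token edge. By (Z2) that edge is $\hat q_iq_i$, and again the walk continues along $L_i$.

Now suppose $q_i$ is the last site of its zone $Z$. Let $q_h$ be the first site of $Z$, so that the walk entered $Z$ along $L_{h-1}$. Since $i<k\le m$, the zone $Z$ contains neither $\hat q_k$ nor an end of $L_m$. Thus the edges of the tour with exactly one endpoint in $Z$ are $L_{h-1}$, $L_i$, and the crossing edges at the gate of $Z$.

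The total number of these edges is even, so the gate meets either no crossing edges or two. In the second case the gate meets no other edge of the tour, and cannot be reached from inside $Z$. In both cases the walk leaves $Z$ along $L_i$. This completes the induction.

After $L_{k-1}$ the walk is either at $r$, or at $\hat q_k$, from where it follows the edge $\hat q_kr$. It has returned to $r$ without using $L_m$. This contradicts the definition of a tour, and proves the claim.

\smallskip
\emph{From tours to selections.} By the claim, every hexagon contributes an edge of its token, and we obtain a selection. Each station $\hat q_i$ meets $L_{i-1}$ and exactly one more edge. If this edge is $L_i$, then $q_i$ meets two token edges. Otherwise $L_i$ starts at $q_i$, and each of $\hat q_i$ and $q_i$ meets exactly one token edge. So the multigraph of the selection is $2$-regular.

A cycle of this multigraph with no marked edge would be a cycle of the tour that avoids $r$. Hence every cycle has a marked edge, and by Lemma~\ref{l:cross} every cycle lies in one zone. By (Z2), all marked edges on a cycle that is not a loop come from the station of the last site of that zone. This station meets at most one token edge. Therefore the selection is valid.

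\smallskip
\emph{From selections to tours.} In a valid selection each station meets at most one selected edge, since two would give two marked edges on the same cycle. The ends of the links are then forced. The second end of $L_i$ is at $\hat q_{i+1}$, or at $r$ if $i=m$. For $i\geq1$, the first end of $L_i$ is at $q_i$ if $\hat q_i$ meets a selected edge, and at $\hat q_i$ otherwise.

A cycle of the selection whose marked edge comes from $\hat q_i$ unfolds into a path from $\hat q_i$ to $q_i$. This path connects $L_{i-1}$ to $L_i$. Every site lies on one such path, so we obtain a tour. By Lemma~\ref{l:hex}, it is the only tour that gives this selection.
\end{proof}

\subsection{A zone for the reader}

\begin{proposition}\label{p:zones}
Given a network, one can construct a zone system whose tokens have three or four edges, and whose valid selections are in bijection with the flows. The construction and both directions of the bijection are computable in polynomial time.
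\end{proposition}

\begin{proof}
Subdivide every arc between two readers by a merge. This does not change the set of flows.

Each merge gets a zone with a single site $q$, and each arc at this merge gets the \emph{half-token} $(\hat q,q)$. Each reader gets a zone with three sites $g,p,q$, where $g$ is the gate and $q$ is the last site. Its five arcs get the following half-tokens:
\[
b_0:\ (\hat g,g),\qquad b_1:\ (\hat p,p,g),\qquad a':\ (\hat q,q,g),\qquad
a:\ (\hat q,q,p,g),\qquad c:\ (\hat q,p,q,g).
\]
The token of an arc consists of its two half-tokens, joined by a crossing edge between the two gates. Conditions (Z1) and (Z2) hold.

By Lemma~\ref{l:cross}, in a valid selection each token selects an edge inside one of its two zones. We say that the token is \emph{present} in that zone. Give an arc the value $0$ if its token is present at its tail, and the value $1$ if it is present at its head. Validity can now be checked zone by zone.

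At a merge, validity says that exactly one token is present, and that token selects its loop. The number of tokens present is the sum of the incoming values, plus one, minus the outgoing value. So this is the flow condition.

At a reader, there is only one marked edge that is not a loop, namely the edge $\hat qp$ of the token $c$. The cycles on $\{g,p,q\}$ must therefore take one of three forms.
\begin{itemize}
\item \emph{Three loops.} The loop at $g$ comes from $b_0$, the loop at $p$ from $b_1$, and the loop at $q$ from $a'$ or $a$.
\item \emph{A $2$-cycle and a loop.} The $2$-cycle consists of $\hat qp$ from $c$ and $qp$ from $a$. The loop at $g$ comes from $b_0$.
\item \emph{A triangle.} It consists of $\hat qp$ from $c$, the edge $qg$ from $a'$, and the edge $pg$ from $b_1$ or $a$.
\end{itemize}
This gives exactly five possibilities. An incoming arc has value $1$ when its token is present, and an outgoing arc has value $1$ when its token is absent. We obtain:
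\[
\begin{array}{c|ccccc}
\text{tokens present}&\{b_0,b_1,a'\}&\{b_0,b_1,a\}&\{c,a,b_0\}&\{c,a',b_1\}&\{c,a',a\}\\\hline
\text{arcs with value }1&\varnothing&\{a,a'\}&\{a,a',c,b_1\}&\{c,b_0\}&\{a,c,b_0,b_1\}
\end{array}
\]
These are the five states in \eqref{eq:states}, each occurring once. Hence valid selections are in bijection with flows.

The tokens of the arcs $a$ and $c$ at a reader have five edges, and all other tokens have three or four. In a token with five edges, the vertices $v_2,v_3$ lie in the zone of the reader. Applying Lemma~\ref{l:split} to each such token completes the proof.
\end{proof}

\subsection{Proof of the completeness theorem}

\begin{proof}[Proof of Theorem~\ref{t:main}]
A Hamiltonian graph with odd degrees has minimum degree at least three, and an unrooted instance can be rooted at any edge of $H$. So all versions of the problem are in \PPAD{} by Proposition~\ref{p:member}.

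For hardness, start with an instance of \textsc{Pure-Circuit}, and apply Propositions \ref{p:net}, \ref{p:zones} and~\ref{p:backbone} in turn. We obtain a bipartite graph $G$ with all degrees in $T$ equal to three, and an edge $e$. The zero flow gives a Hamiltonian cycle $H$ through $e$. Any other Hamiltonian cycle through $e$ gives a nonzero flow, and hence a solution of the instance.

Now apply Lemma~\ref{l:parity}, and take the cycle corresponding to $(H,H)$. This is a rooted instance of \textsc{BipartiteSmith}. Any solution of it corresponds to a pair with an entry different from $H$. By Theorem~\ref{t:pure}, the rooted version is \PPAD-hard. Lemma~\ref{l:root} removes the root in the same way. The two versions with the relaxed degree condition contain these as special cases.
\end{proof}

\section{Open problems}\label{s:open}

\subsection{Counting}
(1) Is $N_e(G)/2$ in \SP{} for all cubic graphs? This is the question of \cite{IP22} in full, and we do not resolve it. Our sign depends on the bijection between the color classes that a Hamiltonian cycle defines. Corollary~\ref{c:SP} shows that any evidence for the conjecture in \cite{Pak22} must come from non-bipartite graphs.

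\subsection{Searching}
(2) Is \textsc{BipartiteSmith} \PPAD-hard on cubic graphs? It is in \PPAD{} by Proposition~\ref{p:member}. The root in Proposition~\ref{p:backbone} has unbounded degree, and the proof relies on the fact that a tour can use only two of its edges.

\begin{thebibliography}{DFHM22}
\small

\bibitem[BKN23]{BKN23} A.~Bj\"orklund, P.~Kaski and J.~Nederlof, Another Hamiltonian cycle in bipartite Pfaffian graphs, arXiv:2308.01574.

\bibitem[Cam01]{Cam01} K.~Cameron, Thomason's algorithm for finding a second Hamiltonian circuit through a given edge in a cubic graph is exponential on Krawczyk's graphs, \emph{Discrete Math.} \textbf{235} (2001), 69--77.

\bibitem[DFHM22]{DFHM22} A.~Deligkas, J.~Fearnley, A.~Hollender and T.~Melissourgos, Pure-Circuit: Tight inapproximability for PPAD, arXiv:2209.15149.

\bibitem[DMSZ20]{DMSZ20} A.~Deligkas, G.~B.~Mertzios, P.~G.~Spirakis and V.~Zamaraev, Exact and approximate algorithms for computing a second Hamiltonian cycle, arXiv:2004.06036.

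\bibitem[FT82]{FT82} E.~Fredkin and T.~Toffoli, Conservative logic, \emph{Internat. J. Theoret. Phys.} \textbf{21} (1982), 219--253.

\bibitem[IP22]{IP22} C.~Ikenmeyer and I.~Pak, What is in \#P and what is not?, arXiv:2204.13149.

\bibitem[Kra99]{Kra99} A.~Krawczyk, The complexity of finding a second Hamiltonian cycle in cubic graphs, \emph{J. Comput. System Sci.} \textbf{58} (1999), 641--647.

\bibitem[Pak22]{Pak22} I.~Pak, What is a combinatorial interpretation?, arXiv:2209.06142.

\bibitem[Pap94]{Pap94} C.~H.~Papadimitriou, On the complexity of the parity argument and other inefficient proofs of existence, \emph{J. Comput. System Sci.} \textbf{48} (1994), 498--532.

\bibitem[Sha74]{Sha74} L.~S.~Shapley, A note on the Lemke--Howson algorithm, \emph{Math. Programming Stud.} \textbf{1} (1974), 175--189.

\bibitem[Tho78]{Tho78} A.~G.~Thomason, Hamiltonian cycles and uniquely edge colourable graphs, \emph{Ann. Discrete Math.} \textbf{3} (1978), 259--268.

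\bibitem[Tho96]{Tho96} C.~Thomassen, On the number of Hamiltonian cycles in bipartite graphs, \emph{Combin. Probab. Comput.} \textbf{5} (1996), 437--442.

\bibitem[Tut46]{Tut46} W.~T.~Tutte, On Hamiltonian circuits, \emph{J. London Math. Soc.} \textbf{21} (1946), 98--101.

\bibitem[VvS15]{VvS15} L.~A.~V\'egh and B.~von Stengel, Oriented Euler complexes and signed perfect matchings, \emph{Math. Program.} \textbf{150} (2015), 153--178.

\end{thebibliography}
\end{document}
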